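\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{df}[theo]{Definition}
\newtheorem{hyp}{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Hc}{\mathcal H}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Poi}{Poi}

\title{Lossy Gaussian boson sampling beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $n$ squeezed states of light sent through an arbitrary lossy linear network with $m$ outputs and transmission at most $\eta$. The known polynomial-time classical samplers for arbitrary networks stop when about $\sqrt n$ photons survive. We give a sampler with total variation error $\delta$, running in time polynomial in $m/\delta$, as soon as $\eta\le\exp(-C\sqrt{\log(m/\delta)})$. For polynomial $m/\delta$, this allows $n^{1-o(1)}$ surviving photons. When every input is squeezed and the losses are comparable, $\eta\le c_0/\log^4(m/\delta)$ is enough. The algorithm starts from a Poisson point process and thins it repeatedly.
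\end{abstract}

\section*{Introduction}

Gaussian boson sampling \cite{HKS} is the task of sampling the numbers of photons at the $m$ outputs of a linear optical network fed with $n$ squeezed states. It is a variant of the model of Aaronson and Arkhipov \cite{AA}, and it underlies the large photonic experiments on quantum advantage \cite{Zhong,Madsen}. Its output is a point process whose correlation functions are hafnians \cite{JAQK}. In a real device a photon reaches the detectors only with some probability $\eta$, which decreases as the network grows. A basic question is how small $\eta$ must be for a classical computer to reproduce the output in polynomial time.

\medskip
The answers known for arbitrary networks share one threshold. For single-photon inputs, Oszmaniec and Brod \cite{OB} and Garc\'ia-Patr\'on, Renema and Shchesnovich \cite{GRS} simulate the device when $o(\sqrt n)$ photons survive. Qi, Brod, Quesada and Garc\'ia-Patr\'on \cite{QBQG} obtain this threshold for Gaussian inputs. The tensor network methods of \cite{LOLJA,OLAFJ} are efficient up to the same scale $\eta n\asymp\sqrt n$. The results we know beyond that scale need a further assumption: detectors with enough false counts \cite{RRC}, a Haar-distributed network \cite{RSG}, or a shallow circuit \cite{Oh}. To our knowledge, it has remained open whether every network can be simulated when $n^\gamma$ photons survive, for any given $\gamma\in(1/2,1)$.

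\medskip
We settle this question for Gaussian inputs, for all $\gamma<1$ at once. Suppose that the squeezing parameters lie in a fixed compact subset of $(0,\infty)$. We show that the photon numbers can be sampled within total variation distance $\delta$, in time polynomial in $m/\delta$, whenever
\[
\eta\le\exp\big(-C\sqrt{\log(m/\delta)}\,\big).
\]
The network is arbitrary, the losses need not be uniform, and the detectors are ideal. For well-conditioned square networks the condition improves to $\eta\le c_0/\log^4(m/\delta)$. We do not reach constant transmission, and we do not treat single-photon inputs.

\medskip
Our heuristic for the square-root barrier follows the analysis of determinantal random balls by Breton, Clarenne and Gobard \cite{BCG}. They use that independent marks preserve the determinantal form of a Laplace transform, and they expand its logarithm in traces. The first trace is Poissonian, and the others are negligible because the marked kernel has a small Hilbert--Schmidt norm. Photon numbers have a Laplace transform of the same type, and a direct use of this argument stops exactly at $\sqrt n$. To go further, we add Poisson noise to the photons, mark each point by its origin, and study the marks given the positions. In this conditional problem the Poissonian term can be traded for a diagonal shift of the kernel. Outside small clusters, the remaining interaction is small in operator norm, and the shift absorbs it exactly.

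\medskip
Several other ideas are borrowed. That noise can make a phase-space representation positive goes back to \cite{RRC}. A Gaussian state is split into a simple state and a random displacement in \cite{OLAFJ}. Conditioning on a random superset is the principle of the field dynamics \cite{CFYZ,CE} and of intermediate sampling for determinantal processes \cite{Der}. The log-concave auxiliary field is as in \cite{BB}, and our bound on random submatrices follows the decoupling method of \cite{BT,Tr08}.

\medskip
Section~\ref{sec:model} describes the model. The main results, Theorems~\ref{th:main} and~\ref{th:square}, are stated and proved in Section~\ref{sec:sim}. Section~\ref{sec:ex} contains examples and Section~\ref{sec:com} discusses what remains open. Appendix~\ref{sec:app} collects the facts on Gaussian functionals and the two quoted theorems that we need.

\section{Lossy Gaussian boson sampling model}\label{sec:model}

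We identify $\C^k$ with $\R^{2k}$. A complex matrix also denotes the real matrix of the same linear map, so that the real transpose ${}^T$ is the complex adjoint. The operator norm is $\|\cdot\|$, and $\preceq$ is the order on symmetric matrices. For a real symmetric matrix $A$ and a polynomial $f$, set
\[
\Hc_A=\exp\Big(\frac12\sum_{a,b}A_{ab}\,\partial_a\partial_b\Big),\qquad \langle f\rangle_A=(\Hc_Af)(0).
\]
When $A\succeq0$, $\langle f\rangle_A$ is the mean of $f$ under the centered Gaussian law with covariance $A$. Our matrices will usually be indefinite; the rules of computation are in Appendix~\ref{sec:app}.

The input is a centered Gaussian state on $n$ modes. Let $\Sigma$ be its normally ordered covariance, that is, the Wigner covariance of the amplitudes $\beta\in\C^n$ minus the vacuum value $I/4$. Inputs left in the vacuum are not counted among the $n$ modes. Throughout, $\kappa\ge1$ is a fixed constant.

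\begin{hyp}\label{hyp}
$\|\Sigma\|\le\kappa$, and $\langle|u\beta|^2\rangle_\Sigma\ge1/\kappa$ for every unit row vector $u\in\C^n$.
\end{hyp}

For squeezed vacua with parameters $r_j$, the matrix $\Sigma$ is diagonal with entries $(e^{\pm2r_j}-1)/4$, and $\langle|u\beta|^2\rangle_\Sigma=\sum_j|u_j|^2\sinh^2r_j$. Hypothesis~\ref{hyp} thus holds when the $r_j$ lie in a fixed compact subset of $(0,\infty)$.

A lossy network is a complex $m\times n$ matrix $V$ with $\|V\|\le1$. The vector $X=(X_1,\dots,X_m)$ of photon numbers satisfies
\begin{equation}\label{eq:gen}
\E\prod_{i}z_i^{X_i}=\Det\big(I+2\Sigma V^T(I-Z)V\big)^{-1/2},\qquad z\in[0,1]^m,
\end{equation}
where $Z$ multiplies the $i$th complex coordinate by $z_i$. This is the photodetection formula of \cite{KK} for a Gaussian state, and it is the generating function of the hafnian law of \cite{HKS}. The only fact from physics that we use is that \eqref{eq:gen} defines a probability law for every contraction $V$, with any number of rows.

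Keeping each photon at output $i$ independently with probability $q$ replaces $1-z_i$ by $q(1-z_i)$. It therefore multiplies the row $V_i$ by $\sqrt q$. This is the counterpart of the marking rule of \cite{BCG}.

From now on, Hypothesis~\ref{hyp} is in force, $n\le m$, and
\begin{equation}\label{eq:eta}
\|V\|^2\le\eta\le\frac1{6144\,\kappa^3}.
\end{equation}
Put $p_i=\|V_i\|^2\le\eta$ and $u_i=V_i/\sqrt{p_i}$. Outputs with $p_i=0$ receive no photon and are ignored. As a real matrix, $u_i$ is $2\times2n$, and
\begin{equation}\label{eq:frame}
u_iu_i^T=I_2,\qquad \sum_ip_i\,u_i^Tu_i\preceq\eta I .
\end{equation}

\begin{prop}\label{pr:law}
The matrix $A=(I+2\Sigma V^TV)^{-1}\Sigma$ is symmetric and satisfies
\begin{equation}\label{eq:A}
\|A\|\le2\kappa,\qquad\langle|u\beta|^2\rangle_A\ge\frac1{2\kappa}\quad\text{for every unit row vector }u .
\end{equation}
Moreover, as power series in $z$,
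\begin{equation}\label{eq:gen2}
\E\prod_iz_i^{X_i}=\Pp(X=0)\,\Big\langle\exp\sum_iz_ip_i|u_i\beta|^2\Big\rangle_A .
\end{equation}
\end{prop}

\begin{proof}
Since $\|2\Sigma V^TV\|\le2\kappa\eta\le1/2$, the Neumann series for $A$ converges. Its terms are symmetric, and $\|A\|\le2\kappa$. Next, $\|A-\Sigma\|=\|2\Sigma V^TVA\|\le4\kappa^2\eta$, so that
\[
\langle|u\beta|^2\rangle_A=\Tr(uAu^T)\ge\frac1\kappa-8\kappa^2\eta\ge\frac1{2\kappa}.
\]
Finally, $I+2\Sigma V^T(I-Z)V=(I+2\Sigma V^TV)(I-2AV^TZV)$, and \eqref{eq:gen2} follows from \eqref{eq:gen} and \eqref{eq:det}.
\end{proof}

Running times below count operations on real numbers and draws of uniform or Gaussian variables at unit cost. The polynomials that bound them may depend on $\kappa$.

\section{Classical simulation}\label{sec:sim}

For $\nu\in\R_+^m$, let $\Poi(\nu)$ denote a vector of independent Poisson variables with means $\nu_i$. For $\Lambda\ge0$ we introduce the noisy counts
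\[
Y^\Lambda=X+\Poi(\Lambda p),
\]
the two terms being independent. Our goal is to sample $Y^0=X$.

We represent a count vector $y$ by its \emph{list}: a finite set $T$ with a map $t\mapsto i(t)$ taking each value $i$ exactly $y_i$ times. We write $u_t$ for $u_{i(t)}$, and similarly for other quantities indexed by outputs. Define the $2\times2$ blocks
\[
\Gamma(i,j)=u_iAu_j^T,
\]
and let $\Gamma_T=(\Gamma(t,t'))_{t,t'\in T}$. This is a real symmetric matrix acting on $\C^T$.

\subsection*{Heuristics}

This paragraph is motivation only. Expand the logarithm of \eqref{eq:gen} in traces, as in \cite{BCG}. The first term is linear in $z$ and describes a Poisson process. The others are controlled by the squared Hilbert--Schmidt norm of the kernel, which is of order $n\eta^2$. This is the square-root barrier. The obstruction to a Poisson approximation is real, since about $n\eta^2$ pairs of photons born together survive.

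Now suppose that $Y^\Lambda$ has been observed for a moderate $\Lambda$. It remains to decide which points of its list $T$ are photons, and this involves only $\Gamma_T$. The list has about $\Lambda\eta n$ points, whose vectors $u_t$ lie in dimension $n$. Most of these vectors are therefore nearly orthogonal. The Hilbert--Schmidt norm of the interaction between them is still large. Its operator norm, however, becomes small once a few small clusters are set aside.

\subsection*{General strategy}

We start from a level $\Lambda$ so high that $Y^\Lambda$ is almost Poissonian, and we lower the level step by step. For $0\le\Lambda'<\Lambda$, couple the two levels by $Y^\Lambda=Y^{\Lambda'}+\Poi((\Lambda-\Lambda')p)$.

\begin{prop}\label{pr:post}
Let $T$ be the list of $y$. Choose $S\subset T$ with probability proportional to
\begin{equation}\label{eq:post}
(\Lambda-\Lambda')^{|T\setminus S|}\,\Big\langle\prod_{t\in S}\big(\Lambda'+|\alpha_t|^2\big)\Big\rangle_{\Gamma_T}.
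\end{equation}
Then the count vector of $S$ has the law of $Y^{\Lambda'}$ given $Y^\Lambda=y$.
\end{prop}

\begin{proof}
Multiplying \eqref{eq:gen2} by $\exp(\Lambda'\sum_ip_i(z_i-1))$ gives
\[
\Pp(Y^{\Lambda'}=y')\propto F(y')\prod_i\frac{p_i^{y'_i}}{y'_i!},\qquad F(y')=\Big\langle\prod_i\big(\Lambda'+|u_i\beta|^2\big)^{y'_i}\Big\rangle_A .
\]
In particular $F\ge0$. By Bayes' formula, the conditional probability of $y'$ is proportional to $F(y')\prod_i\binom{y_i}{y'_i}(\Lambda-\Lambda')^{y_i-y'_i}$. The binomial coefficients count the subsets $S$ with count vector $y'$. For each of them, $F(y')$ equals the bracket in \eqref{eq:post}, by the change of variables $\alpha_t=u_t\beta$.
\end{proof}

The brackets $\langle\prod_{t\in S}|\alpha_t|^2\rangle_{\Gamma_T}$ are the coefficients of the square-free monomials in
\[
\Det(I-2\Gamma_TZ)^{-1/2}=\exp\Big(\sum_{t\in T}z_t\Tr\Gamma(t,t)+\sum_{k\ge2}\frac1{2k}\Tr\,(2\Gamma_TZ)^k\Big),
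\]
where $Z$ now acts on $\C^T$. In the terms $k\ge2$, a diagonal block $\Gamma(t,t)$ always comes with a factor $z_t^2$. Hence the diagonal acts on \eqref{eq:post} only through the Poissonian term, and shifting it amounts to changing the noise. We use this in the form
\begin{equation}\label{eq:shift}
\Hc_{-\varepsilon I}\prod_{t\in S}\big(\Lambda'+|\alpha_t|^2\big)=\prod_{t\in S}\big(\Lambda'-2\varepsilon+|\alpha_t|^2\big),
\end{equation}
which holds because the Laplacian of $|\alpha_t|^2$ is $4$. Such a shift can turn an indefinite matrix of small norm into a true covariance. This leads to the following notion.

\begin{df}\label{df:split}
An \emph{$L$-splitting} of $T$ for the levels $(\Lambda,\Lambda')$ consists of a partition of $T$ into blocks $c$ of at most $L$ points and a decomposition $\Gamma_T=D+B$, with $D=\bigoplus_cD_c$ symmetric, such that:
\begin{enumerate}[(a)]
\item $0\preceq B\preceq\frac{\Lambda}{48L}I$;
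\item the absolute values of the entries of each $D_c$ sum to at most $\Lambda/4$;
\item for each block $c$ and each $S\subset c$, the polynomial $w_S=\Hc_{D_c}\prod_{t\in S}(\Lambda'+|\alpha_t|^2)$ is nonnegative on $\C^c$.
\end{enumerate}
\end{df}

\begin{prop}\label{pr:step}
Given an $L$-splitting, the law \eqref{eq:post} can be sampled within total variation distance $\delta'$ in time polynomial in $|T|$, $6^L$ and $1/\delta'$.
\end{prop}

\begin{proof}
Write $B=QQ^T$ with $Q$ square. On pairs $(g,S)$ with $g\in\R^{2|T|}$ and $S\subset T$, consider the density
\[
e^{-|g|^2/2}\prod_c(\Lambda-\Lambda')^{|c\setminus S|}\,w_{S\cap c}\big((Qg)_c\big).
\]
It is nonnegative by (c). Integration in $g$ applies $\langle\cdot\rangle_B$, and $\Hc_B\Hc_D=\Hc_{\Gamma_T}$. The marginal law of $S$ is therefore \eqref{eq:post}. Summing over $S$ instead shows that the density of $g$ is proportional to $e^{-U}$, where
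\[
U(g)=\frac{|g|^2}2-\sum_c\log W_c\big((Qg)_c\big),\qquad W_c=\Hc_{D_c}f_c,\qquad f_c=\prod_{t\in c}\big(\Lambda+|\alpha_t|^2\big).
\]

We show that $U$ is uniformly convex. For $\varphi=\Lambda+|\alpha_t|^2$, the first partial derivatives are bounded by $\varphi/\sqrt\Lambda$, the second ones by $2\varphi/\Lambda$, and the others vanish. Thus $|\partial^\gamma f_c|\le(2/\Lambda)^{|\gamma|/2}f_c$ for every multi-index $\gamma$. Expanding $\Hc_{D_c}$ and using (b), we get
\[
|\partial^\gamma W_c-\partial^\gamma f_c|\le(e^{1/4}-1)(2/\Lambda)^{|\gamma|/2}f_c\le0.3\,(2/\Lambda)^{|\gamma|/2}f_c .
\]
It follows that $W_c\ge0.7f_c>0$ and $|\partial^\gamma W_c|\le2(2/\Lambda)^{|\gamma|/2}W_c$. The entries of the Hessian of $\log W_c$ are then bounded by $4/\Lambda+8/\Lambda$, and its norm by $24L/\Lambda$. With (a), this gives
\[
\tfrac12I\preceq\nabla^2U\preceq\tfrac32I .
\]
Since $U$ is even, its minimum is at $0$, and Theorem~\ref{th:lmc} provides a sample of $g$ within distance $\delta'$.

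Given $g$, the sets $S\cap c$ are independent, and each is sampled by enumeration. The polynomials $w_S$ and $W_c$ have degree at most $2$ in each $\alpha_t$. They lie in a space of dimension at most $6^L$, on which $\Hc_{D_c}$ is the exponential of a nilpotent matrix. They and their gradients are therefore computed in the stated time.
\end{proof}

We now fix the parameters. Let $\delta\in(0,1/2]$ be the target error. Let $\ell\ge1$ and $L$ be integers with $\sqrt\ell\le L\le\ell$, to be chosen later, and set
\begin{equation}\label{eq:levels}
\Lambda_j=48^j\cdot384\,\kappa L^2,\qquad J=\min\big\{j\ge0:\Lambda_j\ge(8\kappa m/\delta)^2\big\}.
\end{equation}
The algorithm draws $\Poi(\Lambda_Jp)$ and applies Proposition~\ref{pr:step} along the levels $\Lambda_J,\dots,\Lambda_0,0$. It remains to show that splittings exist and can be found, with high probability under the \emph{true} law of each $Y^{\Lambda_j}$.

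\subsection*{Poissonian estimates}

The marking rule reduces this task to a question on Poisson processes.

\begin{prop}\label{pr:dom}
For $\Lambda\ge16\kappa\ell$, one can couple $Y^\Lambda$ with $\Poi(2\Lambda p)$ so that $Y^\Lambda\le\Poi(2\Lambda p)$ coordinatewise, with probability at least $1-2me^{-\ell}$.
\end{prop}

\begin{proof}
Fix $i$ and consider the network with rows $V_1,\dots,V_{i-1},u_i/\sqrt2$. Its squared norm is at most $\eta+1/2\le1$, so \eqref{eq:gen} defines a law for it. Let $N_i$ be the count at its last output. By the marking rule, keeping each of these $N_i$ photons with probability $2p_i$ produces, together with the first $i-1$ counts, the law of $(X_1,\dots,X_i)$. Moreover,
\[
\E z^{N_i}=\Det\big(I_2+(1-z)u_i\Sigma u_i^T\big)^{-1/2}.
\]
The right side is analytic near $[0,1+1/\kappa)$. By Pringsheim's theorem, the identity extends to this interval. At $z=1+1/(2\kappa)$ the right side is at most $2$. With $k=\lceil3\kappa\ell\rceil\le4\kappa\ell$, we obtain
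\[
\Pp(N_i>k)\le2\big(1+\tfrac1{2\kappa}\big)^{-k}\le2e^{-\ell}.
\]

Now build $X$ one coordinate at a time. Draw $N_i$ from its conditional law given $X_1,\dots,X_{i-1}$. Take a fresh sequence of Bernoulli marks with parameter $2p_i$. Let $X_i$ be the sum of the first $N_i$ marks and $\widetilde X_i$ the sum of the first $k$. Then $X$ has the correct law, the $\widetilde X_i$ are independent, and $X\le\widetilde X$ unless some $N_i$ exceeds $k$.

A Bernoulli variable with parameter $q\le1/2$ is dominated by a Poisson variable with mean $2q$. Hence $\widetilde X$ is dominated by $\Poi(4kp)$, and so by $\Poi(\Lambda p)$. Adding the noise completes the proof.
\end{proof}

Write $|\Gamma(i,j)|$ for the Frobenius norm of a block, and fix $\tau\in(0,1]$. Join two points $t,t'$ of a list when $|\Gamma(t,t')|>\tau$. The connected components of this graph are called \emph{clusters}. Let
\[
R_T=\Gamma_T-\bigoplus_{c\text{ cluster}}\Gamma_c
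\]
be the interaction between different clusters.

\begin{prop}\label{pr:clu}
Assume that
\begin{equation}\label{eq:theta}
\theta:=16\kappa^2\Lambda_0\eta\le\tau^2e^{-1-\ell/L}.
\end{equation}
With probability at least $1-50m^2\ell e^{-\ell}$, the list $T$ of $Y^{\Lambda_0}$ has all its clusters of size at most $L$, and $\|R_T\|\le146\,\tau\ell$.
\end{prop}

\begin{proof}
Let $\Pi$ be the list of $\Poi(\mu)$, where $\mu=2\Lambda_0p$. By Proposition~\ref{pr:dom}, we may assume that $T\subset\Pi$, at a cost $2me^{-\ell}$ in probability. From \eqref{eq:frame} and \eqref{eq:A},
\begin{equation}\label{eq:rows}
\sum_i\mu_i\le m,\qquad\sum_j\mu_j|\Gamma(i,j)|^2\le\theta,\qquad\big\|\big(\sqrt{\mu_i}\,\Gamma(i,j)\sqrt{\mu_j}\big)_{i,j}\big\|\le\theta .
\end{equation}
In particular, the outputs $j$ with $|\Gamma(i,j)|>\tau$ have total $\mu$-mass at most $\theta/\tau^2$.

A cluster with more than $L$ points contains a tree on $L+1$ points. By Cayley's formula, the mean number of such trees in $\Pi$ is at most
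\[
\frac{(L+1)^{L-1}}{(L+1)!}\,m\Big(\frac\theta{\tau^2}\Big)^L\le m\Big(\frac{e\theta}{\tau^2}\Big)^L\le me^{-\ell}.
\]

Next, put $K(i,j)=\Gamma(i,j)\mathbf 1_{\{|\Gamma(i,j)|\le\tau\}}$. We have $\sum_j\mu_j|\Gamma(i,j)-K(i,j)|\le\theta/\tau$. Schur's test and \eqref{eq:rows} then give
\begin{equation}\label{eq:Kop}
\big\|\big(\sqrt{\mu_i}\,K(i,j)\sqrt{\mu_j}\big)_{i,j}\big\|\le\theta+\theta/\tau\le2\tau .
\end{equation}
Between different clusters $\Gamma$ and $K$ agree, so $R_T=K_T-\bigoplus_cK_c$. Thus $\|R_T\|\le2\|K_T\|\le2\|K_\Pi\|$. The conclusion follows from the next lemma by adding the probabilities of failure.
\end{proof}

\begin{lemma}\label{le:norm}
With the above notation, $\Pp(\|K_\Pi\|>73\,\tau\ell)\le\big(5m(8m+\ell)+1\big)e^{-\ell}$.
\end{lemma}

\begin{proof}
Split $\Pi$ by fair coin tosses into two independent Poisson lists $\Pi'$ and $\Pi''$. Let $K'$ be the submatrix of $K_\Pi$ with rows in $\Pi'$ and columns in $\Pi''$. We apply \eqref{eq:chernoff} three times, recalling that $\theta\le\tau^2$.

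First, in dimension one, outside an event of probability $me^{-\ell}$,
\[
\sum_{t\in\Pi'}|K(t,j)|^2\le8\theta+\tau^2\ell\le9\tau^2\ell\qquad\text{for all }j .
\]

Second, let $a_i=(K(i,j)\sqrt{\mu_j})_j$, a $2\times2m$ matrix. We have $\|a_i\|^2\le\tau^2$ by \eqref{eq:rows}, and $\|\sum_i\mu_ia_i^Ta_i\|\le4\tau^2$ by \eqref{eq:Kop}. Hence $\|\sum_{t\in\Pi'}a_t^Ta_t\|\le33\tau^2\ell$ outside an event of probability $2me^{-\ell}$.

Third, fix $\Pi'$ satisfying these two bounds, and let $b_j=(K(t,j))_{t\in\Pi'}$ be the block columns. They span a space of dimension at most $2m$, and
\[
\|b_j\|^2\le9\tau^2\ell,\qquad\Big\|\sum_j\mu_jb_jb_j^T\Big\|=\Big\|\sum_{t\in\Pi'}a_t^Ta_t\Big\|\le33\tau^2\ell .
\]
Outside a further event of probability $2me^{-\ell}$,
\[
\|K'\|^2=\Big\|\sum_{t\in\Pi''}b_tb_t^T\Big\|\le264\tau^2\ell+9\tau^2\ell^2\le(17\tau\ell)^2 .
\]
Altogether, $\Pp(\|K'\|>17\tau\ell)\le5me^{-\ell}$.

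By \eqref{eq:chernoff} and Markov's inequality, outside an event of the probability stated in the lemma,
\[
|\Pi|\le8m+\ell\qquad\text{and}\qquad\Pp\big(\|K'\|>17\tau\ell\,\big|\,\Pi\big)\le\frac1{8m+\ell}.
\]
Since $\|K'\|\le\tau|\Pi|$ always holds, these bounds imply $\E[\|K'\|\mid\Pi]\le17\tau\ell+\tau$. Pad $K'$ with zeros. Then $4\E[K'\mid\Pi]$ is $K_\Pi$ with its diagonal blocks removed, and those blocks have norm at most $\tau$. Therefore $\|K_\Pi\|\le68\tau\ell+5\tau\le73\tau\ell$.
\end{proof}

\subsection{Removing most of the noise}

Down to the level $\Lambda_0$, no cluster is needed: the Poissonian term absorbs the whole kernel.

\begin{prop}\label{pr:high}
Let $j\ge1$. With probability at least $1-4me^{-\ell}$, the list $T$ of $Y^{\Lambda_j}$ satisfies $\|\Gamma_T\|\le\Lambda_{j-1}/2$. In that case the partition into singletons, with
\[
D=-\tfrac12\Lambda_{j-1}I,\qquad B=\Gamma_T+\tfrac12\Lambda_{j-1}I,
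\]
is a $1$-splitting for $(\Lambda_j,\Lambda_{j-1})$.
\end{prop}

\begin{proof}
Combine Proposition~\ref{pr:dom} with \eqref{eq:chernoff}, applied to the matrices $u_i^Tu_i$. With the stated probability,
\[
\|\Gamma_T\|\le\|A\|\,\Big\|\sum_{t\in T}u_t^Tu_t\Big\|\le2\kappa(16\Lambda_j\eta+\ell)\le\frac{\Lambda_j}{192}+\frac{\Lambda_j}{192}=\frac{\Lambda_{j-1}}2,
\]
by \eqref{eq:eta} and $\Lambda_j\ge384\kappa\ell$. Conditions (a) and (b) follow at once. By \eqref{eq:shift}, $w_{\{t\}}=|\alpha_t|^2$, which gives (c).
\end{proof}

\subsection{Arbitrary networks}

\begin{theo}\label{th:main}
Assume Hypothesis~\ref{hyp}. There are a constant $C=C(\kappa)$ and a randomized classical algorithm with the following property. Given $\Sigma$, $\delta\in(0,1/2]$ and any $m\times n$ network $V$ with $n\le m$ and
\[
\|V\|^2\le\exp\big(-C\sqrt{\log(m/\delta)}\,\big),
\]
it returns, in time polynomial in $m/\delta$, a vector whose law is within total variation distance $\delta$ of the law of $X$.
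\end{theo}

In the last step, from $\Lambda_0$ to $0$, there is no noise left to pay for the shift \eqref{eq:shift}. The photons themselves can pay for a small one.

\begin{prop}\label{pr:last}
Let $\varepsilon=e^{-36\kappa^2L}$. Suppose that the clusters of $T$ have size at most $L$ and that $\|R_T\|\le\varepsilon$. Then the clusters, with $D_c=\Gamma_c-\varepsilon I$ and $B=R_T+\varepsilon I$, form an $L$-splitting for $(\Lambda_0,0)$.
\end{prop}

The proof rests on the following lemma. For a list $S$ and $\alpha\in\C^S$, set
\[
v_S(\alpha)=\Big\langle\prod_{t\in S}|\alpha_t+u_t\beta|^2\Big\rangle_A .
\]

\begin{lemma}\label{le:pos}
If $S'\subset S$ and $|S|\le L$, then for every $\alpha$,
\[
0\le v_{S\setminus S'}(\alpha)\le e^{32\kappa^2L}(2\kappa)^{|S'|}\,v_S(\alpha).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{pr:last}]
We have $0\preceq B\preceq2\varepsilon I$ and $\Lambda_0/(48L)=8\kappa L$, which gives (a). Each $D_c$ has at most $4L^2$ entries, all bounded by $3\kappa$, which gives (b). For $S\subset c$, the identity \eqref{eq:shift} and Lemma~\ref{le:pos} yield
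\[
w_S=\sum_{S'\subset S}(-2\varepsilon)^{|S'|}v_{S\setminus S'}\ge v_S\Big(1-e^{32\kappa^2L}\big((1+4\kappa\varepsilon)^L-1\big)\Big).
\]
Since $8\kappa L\le e^{4\kappa^2L}$, we have $(1+4\kappa\varepsilon)^L-1\le8\kappa\varepsilon L\le e^{-32\kappa^2L}$. Thus $w_S\ge0$, which is (c).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:pos}]
Let $\mathsf N$ and $\mathsf M$ be the matrices associated with $A$ in Appendix~\ref{sec:app}. By \eqref{eq:A}, $\mathsf N\succeq I/(2\kappa)$ and $\|\mathsf M\|\le4\kappa$. After the change of variables $\beta\mapsto\mathsf N^{-1/2}\beta$, we have $\mathsf N=I$ and $\|\mathsf M\|\le8\kappa^2$. The linear forms $u_t$ then have squared norm at least $1/(2\kappa)$. Projecting on the space they span, we may also assume that the complex dimension is $d\le L$.

Let $\|\cdot\|_F$ be the $L^2$ norm of holomorphic polynomials for the standard complex Gaussian law on $\C^d$. For this norm, homogeneous polynomials of different degrees are orthogonal, and $\partial_j$ is the adjoint of multiplication by $\beta_j$. With $q_S=\prod_{t\in S}(\alpha_t+u_t\beta)$, formula \eqref{eq:square} reads
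\[
v_S=\|e^{\Delta/2}q_S\|_F^2,\qquad\Delta=\sum_{j,k}\mathsf M_{jk}\partial_j\partial_k .
\]
If $q$ is homogeneous of degree $h$, then
\[
\sum_j\|\partial_jq\|_F^2=h\|q\|_F^2,\qquad\sum_j\|\beta_jq\|_F^2=(h+d)\|q\|_F^2 .
\]
The operator $\Delta$ is the composition of the gradient, the matrix $\mathsf M$, and the adjoint of $q\mapsto(\beta_jq)_j$. On polynomials of degree at most $L$, its norm is therefore at most $2L\|\mathsf M\|$. Both $e^{\Delta/2}$ and its inverse have norm at most $e^{8\kappa^2L}$ on this space. Consequently, for every subset $S_1\subset S$,
\begin{equation}\label{eq:equiv}
e^{-16\kappa^2L}\|q_{S_1}\|_F^2\le v_{S_1}\le e^{16\kappa^2L}\|q_{S_1}\|_F^2 .
\end{equation}

Finally, let $\phi$ be the operator of multiplication by $\alpha_t+u_t\beta$. Then $\phi^*\phi-\phi\phi^*=\|u_t\|^2I$, so that $\|\phi q\|_F^2\ge\|q\|_F^2/(2\kappa)$ for every $q$. Hence $\|q_{S\setminus S'}\|_F^2\le(2\kappa)^{|S'|}\|q_S\|_F^2$, and \eqref{eq:equiv} concludes the proof.
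\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By \eqref{eq:levels}, $J=O(\log(m/\delta))$ uniformly in $\ell$ and $L$. We can thus take $\ell=\lceil C_0\log(m/\delta)\rceil$, with $C_0=C_0(\kappa)$ so large that
\begin{equation}\label{eq:fail}
(4mJ+50m^2\ell)\,e^{-\ell}\le\delta/4 .
\end{equation}
Choose
\[
L=\lceil\sqrt\ell\,\rceil,\qquad\varepsilon=e^{-36\kappa^2L},\qquad\tau=\frac{\varepsilon}{146\,\ell},\qquad\eta=\|V\|^2 .
\]
The quantities $\Lambda_0$, $1/\tau$ and $e^{\ell/L}$ are all $e^{O(\sqrt\ell)}$. Conditions \eqref{eq:eta} and \eqref{eq:theta} therefore hold if $C$ is large enough.

The algorithm is as follows.
\begin{enumerate}
\item Draw the list of $\Poi(\Lambda_Jp)$. Stop if it has more than $4\Lambda_Jm/\delta$ points.
\item For $j=J,\dots,1$, stop if $\|\Gamma_T\|>\Lambda_{j-1}/2$. Otherwise, thin the current list $T$ using Proposition~\ref{pr:step} and the splitting of Proposition~\ref{pr:high}.
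\item Compute the clusters. Stop if one has more than $L$ points or if $\|R_T\|>\varepsilon$. Otherwise, thin $T$ using the splitting of Proposition~\ref{pr:last}, and return the count vector of the result.
\end{enumerate}
When it stops, the algorithm returns $0$. Each thinning is performed with accuracy $\delta'=\delta/(4J+4)$. The size of the lists, $J$ and $6^L$ are polynomial in $m/\delta$, and so is the running time.

We now bound the error. The distance between a Poisson variable with mean $\nu$ and its translate by $1$ is its largest atom, which is at most $\nu^{-1/2}$. Also, $\E X_i=p_i\Tr(u_i\Sigma u_i^T)\le2\kappa p_i$. Conditioning on $X$, we get
\[
d_{TV}\big(Y^{\Lambda_J},\Poi(\Lambda_Jp)\big)\le\sum_i\frac{\E X_i}{\sqrt{\Lambda_Jp_i}}\le\frac{2\kappa m}{\sqrt{\Lambda_J}}\le\frac\delta4 .
\]
By Markov's inequality, the size test in step~1 changes the output with probability at most $\delta/4$.

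By Proposition~\ref{pr:post}, exact thinning maps the law of each level to the law of the next one. A Markov kernel does not increase total variation distance. Each step of the algorithm therefore adds to the error at most $\delta'$, plus the probability that its test fails under the true law of $Y^{\Lambda_j}$. The terms $\delta'$ sum to $\delta/4$. By Propositions~\ref{pr:high} and~\ref{pr:clu} and by \eqref{eq:fail}, the probabilities of failure sum to at most $\delta/4$. The total error is at most $\delta$.
\end{proof}

\subsection{Well-conditioned square networks}

When the rows of $V$ are uniformly independent, the last shift can be of constant size.

\begin{theo}\label{th:square}
Assume Hypothesis~\ref{hyp}. There is $c_0=c_0(\kappa)>0$ such that the conclusion of Theorem~\ref{th:main} holds whenever $m=n$ and
\[
\frac\eta\kappa I\preceq VV^T\preceq\eta I\qquad\text{for some }0<\eta\le\frac{c_0}{\log^4(m/\delta)} .
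\]
\end{theo}

\begin{proof}
Keep the same $\ell$, and take $L=\ell$, $\varepsilon=1/(4\kappa^2)$ and $\tau=\varepsilon/(146\,\ell)$. Then \eqref{eq:eta} and \eqref{eq:theta} hold if $c_0$ is small, and $6^L$ is still polynomial in $m/\delta$. Only the splitting of step~3 has to be changed.

Suppose that the clusters have size at most $L$ and that $\|R_T\|\le\varepsilon$. By \eqref{eq:A}, $|\Gamma(i,i)|\ge1/(2\sqrt2\kappa)>\tau$. All the points of $T$ at a given output therefore belong to the same cluster. Let $O$ be the set of outputs that occur in $T$, and define $P:\C^O\to\C^T$ by $(P\beta)_t=\beta_{i(t)}$. Then $\|P\|^2\le L$, and $PP^T$ is block diagonal along the clusters. Set
\[
D=\bigoplus_c\Gamma_c-\varepsilon PP^T,\qquad B=R_T+\varepsilon PP^T .
\]
We have $R_T=PR_0P^T$, where $R_0$ is a principal submatrix of $R_T$. Hence $0\preceq B\preceq2\varepsilon L\,I$, which gives (a). Condition (b) holds as before.

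For (c), let $\Gamma_O=(\Gamma(i,j))_{i,j\in O}$. For $S\subset c$,
\[
w_S(\alpha)=\Big\langle\prod_{t\in S}|\alpha_t+\beta_{i(t)}|^2\Big\rangle_{\Gamma_O-\varepsilon I}.
\]
Since $p_i\le\eta$, the Gram matrix of the $u_i$ is at least $I/\kappa$. By \eqref{eq:A}, the matrix $\mathsf N$ associated with $\Gamma_O-\varepsilon I$ is at least $(1/(2\kappa^2)-2\varepsilon)I=0$. Formula \eqref{eq:square} shows that $w_S\ge0$. The rest of the proof of Theorem~\ref{th:main} is unchanged.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Uniform loss}

Send $n$ squeezed vacua with a fixed parameter $r>0$ into any unitary interferometer on $m$ modes, with uniform transmission $\eta$. The mean number of detected photons is $\eta n\sinh^2r$. Suppose that $m/\delta$ is polynomial in $n$. Theorem~\ref{th:main} applies as long as this mean is at most $n\exp(-C'\sqrt{\log n})$, for a suitable constant $C'$. This includes $n^\gamma$ for every $\gamma<1$. If all inputs are squeezed, so that $m=n$, Theorem~\ref{th:square} applies up to order $n/\log^4n$ detected photons. Threshold detectors are covered too, since their output is a function of $X$.

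\subsection{Layered circuits}

Suppose that the network has $d$ layers, each with transmission at most a fixed $\rho<1$ in every mode. Then $\|V\|^2\le\rho^d$. Whatever the connectivity of the layers, Theorem~\ref{th:main} applies as soon as
\[
d\ge\frac{C\sqrt{\log(m/\delta)}}{\log(1/\rho)} .
\]
By comparison, the square-root condition requires a depth of order $\log n$.

\section{Comments}\label{sec:com}

\subsection{Constant transmission}

Proposition~\ref{pr:high} only needs $\eta$ to be below a constant. The stronger conditions come from the last step. Clusters can have size of order $\log(m/\delta)/\log(1/\eta)$, and Lemma~\ref{le:pos} loses a factor exponential in this size. Balancing the two gives the square root in Theorem~\ref{th:main}. We do not know whether a small constant transmission suffices for all networks. Our constants are far too large to say anything about existing experiments.

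\subsection{Other inputs}

The lower bound in Hypothesis~\ref{hyp} is used in the last step, so the theorems do not cover squeezing parameters that tend to $0$ with $n$. The additive splitting of the covariance also relies on the input being Gaussian. For single-photon inputs, the corresponding question is not settled by this paper.

\appendix
\section{Appendix: Gaussian functionals and quoted results}\label{sec:app}

For real symmetric matrices $A$ and $B$ and a real matrix $G$, the definition of $\Hc$ gives
\[
\Hc_{A+B}=\Hc_A\Hc_B,\qquad\langle f\circ G\rangle_A=\langle f\rangle_{GAG^T},\qquad(\Hc_Af)(\alpha)=\langle f(\alpha+\cdot)\rangle_A .
\]
As formal power series in the symmetric matrix $Q$,
\begin{equation}\label{eq:det}
\big\langle e^{\beta^TQ\beta}\big\rangle_A=\Det(I-2AQ)^{-1/2}=\exp\sum_{k\ge1}\frac1{2k}\Tr\,(2AQ)^k .
\end{equation}
Indeed, this is a Gaussian integral when $A\succeq0$, and every coefficient is a polynomial in $A$.

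With a matrix $A$ on $\R^{2k}=\C^k$ we associate the Hermitian matrix $\mathsf N_{ij}=\langle\beta_i\bar\beta_j\rangle_A$ and the complex symmetric matrix $\mathsf M_{ij}=\langle\beta_i\beta_j\rangle_A$. The real and imaginary parts of a unit complex linear form are unit real forms, so $\|\mathsf M\|\le2\|A\|$. In complex coordinates, with $\Delta=\sum\mathsf M_{ij}\partial_i\partial_j$,
\[
\Hc_A=\exp\Big(\sum_{i,j}\mathsf N_{ij}\partial_i\bar\partial_j+\tfrac12\Delta+\tfrac12\bar\Delta\Big).
\]
For a holomorphic polynomial $q$, the operator $\Delta$ acts only on the first factor of $q\bar q$, and $\bar\Delta$ only on the second. If $\mathsf N\succeq0$, it follows that
\begin{equation}\label{eq:square}
\langle|q|^2\rangle_A=\E\big|(e^{\Delta/2}q)(\xi)\big|^2\ge0,
\end{equation}
where $\xi$ is a circular complex Gaussian vector with covariance $\mathsf N$.

\begin{theo}[Matrix Chernoff bound, Theorem 1.1 in \cite{Tr12}]
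Let $Q_k$ be finitely many independent positive semidefinite $d\times d$ random matrices, with $\|Q_k\|\le b$ and $\|\sum_k\E Q_k\|\le a$. For $v\ge a$,
\[
\Pp\Big(\Big\|\sum_kQ_k\Big\|\ge v\Big)\le d\,(ea/v)^{v/b}.
\]
\end{theo}

Let $\Pi$ be the list of $\Poi(\mu)$, and let $Q_1,\dots,Q_m$ be deterministic positive semidefinite $d\times d$ matrices of norm at most $b$. Approximating Poisson variables by binomial ones, and using $e^2\le8$, we obtain
\begin{equation}\label{eq:chernoff}
\Pp\Big(\Big\|\sum_{t\in\Pi}Q_t\Big\|>8\Big\|\sum_i\mu_iQ_i\Big\|+b\ell\Big)\le de^{-\ell}.
\end{equation}

\begin{theo}[Langevin sampling, \cite{Dal}]\label{th:lmc}
Let $d\ge2$, and let $U:\R^d\to\R$ be smooth, with $\frac12I\preceq\nabla^2U\preceq\frac32I$ and with its minimum at $0$. For $\delta'\in(0,1/2)$, the Langevin algorithm returns a point whose law is within total variation distance $\delta'$ of the density proportional to $e^{-U}$. It uses a number of evaluations of $\nabla U$, and of other operations, that is polynomial in $d$ and $1/\delta'$.
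\end{theo}

\end{document}
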